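\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Db}{\overline{D}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

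\title{Adelic heights on elliptic surfaces and sublinear bounds for the Mordell-Weil rank}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

\begin{abstract}
We bound the Mordell-Weil rank of an elliptic surface over a number field by means of the arithmetic Hodge index theorem. For a non-isotrivial surface, the rank over the number field is $o(d)$ in every tower of covers with finite branch locus, where $d$ is the degree. No hypothesis on the monodromy groups is needed. For Galois covers the rank is $O(d^{2/3}(\log d)^{1/3})$, and for unramified Galois covers it is $O((d\log d)^{1/2})$. Over $\Q(t)$, the rank is $O((N(h+\log N))^{1/2})$, where $N$ is the degree of the conductor and $h$ is the height of a minimal equation. These bounds prove a conjecture of Silverman, with a power saving, for large classes of surfaces.
\end{abstract}


\section{Introduction}

In this paper we use Arakelov theory to bound the rank of an elliptic curve over a function field whose field of constants is a number field. Let $k$ be a number field, let $S$ be a curve of genus $g$ over $k$ (curves are smooth, projective and geometrically integral), and let $E$ be an elliptic curve over $k(S)$ which is not constant over $\kbar(S)$. If $N$ denotes the degree of its conductor, one has the classical \emph{geometric rank bound}
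\begin{equation}
\label{eq:geom}
\rk E(k(S))\leq \rk E(\kbar(S))\leq N+4g-4.
\end{equation}
Ulmer \cite[\S9]{ulmer} asked whether the arithmetic of $k$ forces the left-hand side to be smaller. Over a finite field it does: Brumer \cite{brumer} gained a factor $\log N$. Silverman \cite[Conjecture~4]{sil04} conjectured that the same gain occurs over number fields, namely that for non-isotrivial $E$
\begin{equation}
\label{eq:Sil}
\rk E(k(S))\ll \frac{N+4g-4}{\log N}.
\end{equation}
The implied constant depends on $k$ and $S$ in the first form of the conjecture, and on $k$ alone in its precise form.

Gillibert and Levin \cite{GL} answered Ulmer's question by $p$-descent. Their bound involves the rational $p$-torsion in the Jacobian of an auxiliary curve. They explain that it would give \eqref{eq:Sil} for large families of surfaces if this torsion were known to be small, but no such estimate is available. One may also reduce modulo a prime and apply Brumer's method. This saves at most a logarithm, and it calls for a small prime of good reduction.

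The evidence behind \eqref{eq:Sil} comes from towers. One fixes $E$ and pulls it back to covers $S'\to S$ of degree $d$ with fixed branch locus; the geometric bound then grows linearly with $d$. Silverman \cite{sil00,sil04} and Ellenberg \cite{ellenberg} improved on it for geometrically Galois covers, by an amount which is governed by the action of $\Gal(\kbar/k)$ on the deck group. Very recently, Dolce and Tropeano \cite{DT} proved that the rank is bounded in abelian covers, even over $\kbar$, and that over $\C$ it can be unbounded in non-abelian ones. For general towers, it does not seem to have been known that the rank is $o(d)$.

We prove this here. We also obtain a power saving for all Galois covers, and a square-root bound over $k(t)$.


\subsection{Covers with fixed branch locus}

Our setting is as follows.
\begin{enumerate}
\item $E$ is a non-isotrivial elliptic curve over $k(S)$.
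\item $\Sigma\subset S(\kbar)$ is its set of points of bad reduction.
\item $T\subset S(\kbar)$ is a finite set, which may meet $\Sigma$.
\item $k'/k$ is a finite extension, and $\pi:S'\to S_{k'}$ is a morphism of curves over $k'$, of degree $d$, which is unramified outside $T$.
\end{enumerate}

The geometric monodromy group of $\pi$ acts on a set with $d$ elements. For each prime $p$, let $p^{a_p}$ be the largest length of an orbit of one of its $p$-subgroups. We put
$$
w(\pi):=\prod_p p^{a_p}.
$$
This integer controls the wild ramification that $\pi$ can acquire modulo primes. It divides $\operatorname{lcm}(1,\dots,d)$, and it equals $d$ when $\pi$ is geometrically Galois.

\begin{thm}
\label{thm:covers}
There is a constant $C$, depending only on $E$ and $T$, with the following properties.
\begin{enumerate}
\item[1)] For every $k'$ and $\pi$ as above,
\begin{equation}
\label{eq:main1}
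\rk E(k'(S'))\leq C\,\bigl([k':k]\;d^2\,\log 2w(\pi)\bigr)^{1/3}.
\end{equation}
\item[2)] If $\pi$ is unramified above at least one point of $\Sigma$, then
\begin{equation}
\label{eq:main2}
\rk E(k'(S'))\leq C\,\bigl([k':k]\;d\,\log 2w(\pi)\bigr)^{1/2}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:towers}
In the following statements the implied constants depend only on $E$ and $T$.
\begin{enumerate}
\item[1)] Let $\cdots\to S_2\to S_1\to S_0=S$ be any tower of curves over $k$, with all steps of degree at least $2$, such that each $S_n\to S$ is unramified outside $T$. Let $d_n$ be the degree of $S_n\to S$. Then
$$
\frac{\rk E(k(S_n))}{d_n}\ll \Bigl(\frac{n}{2^n}\Bigr)^{1/3}\longrightarrow 0.
$$
\item[2)] Let $S'\to S$ be a cover over $k$ of degree $d\geq 2$, unramified outside $T$, which is geometrically Galois or has solvable geometric monodromy. Then
$$
\rk E(k(S'))\ll d^{2/3}(\log d)^{1/3}.
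$$
If it is also unramified above some point of $\Sigma$, then $\rk E(k(S'))\ll (d\log d)^{1/2}$.
\end{enumerate}
\end{cor}

Some comments are in order.
\begin{enumerate}
\item Let $N'$ and $g'$ be the invariants of $E$ over $S'$. Szpiro's inequality \cite[Theorem~5.1]{HS} gives $d\leq 6(N'+2g'-2)$, and clearly $N'\ll d$. Hence the surfaces in Corollary~\ref{cor:towers}, 2) satisfy \eqref{eq:Sil} with a constant which tends to $0$ as $d\to\infty$.
\item Any finite group is allowed as Galois group, and the deck transformations may all be defined over $k$. In the latter case there is no Galois action on the deck group to exploit.
\item In Corollary~\ref{cor:towers}, 1) the covers need not be Galois. Every prime may be a prime of bad reduction for all but finitely many $S_n$.
\item The field of constants is allowed to grow. For Galois covers, \eqref{eq:main1} is $o(d)$ as long as $[k':k]=o(d/\log d)$.
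\end{enumerate}


\subsection{Elliptic curves over $k(t)$}

The same method applies when the base is fixed and the surface varies. Here isotrivial curves are allowed, and the constant is absolute.

\begin{thm}
\label{thm:line}
Let $E$ be an elliptic curve over $k(t)$ which is not constant over $\kbar(t)$, and let $N$ be the degree of its conductor. Let $y^2=x^3+Ax+B$ be an equation for $E$ which is minimal over $k[t]$, and let $h$ be the absolute logarithmic height of the affine point formed by all the coefficients of $A$ and $B$. Then
\begin{equation}
\label{eq:line}
\rk E(k(t))\leq C_0\,\bigl([k:\Q]\;N\,(h+\log N)\bigr)^{1/2},
\end{equation}
where $C_0$ is an absolute constant. In particular, \eqref{eq:Sil} holds for all curves with $h\leq N/(\log N)^2$.
\end{thm}

\begin{exm}
Let $f\in\Z[t]$ be square-free of degree $m\geq 2$, with coefficients of absolute value at most $H$, and let $E$ be the curve $y^2=x^3+f(t)$. The bound \eqref{eq:geom} is $2m+O(1)$. The $2$-descent bound of \cite{GL} asks for the rational $2$-torsion in the Jacobian of the curve $x^3+f(t)=0$. Without any computation, Theorem~\ref{thm:line} gives
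$$
\rk E(\Q(t))\ll \bigl(m\log(mH)\bigr)^{1/2}.
$$
\end{exm}

\begin{rmq}
We do not prove Silverman's conjecture in full. Theorem~\ref{thm:line} gives nothing new once $h$ is as large as $N$, and Theorem~\ref{thm:covers} gives nothing new for a single cover whose monodromy is the full symmetric or alternating group. Since the degree of the field of constants appears in our bounds, they do not bound the rank over $\kbar$.
\end{rmq}


\subsection{The method}

Building on work of Tate and Silverman, DeMarco and Mavraki \cite{DM20,DM23} attached to each section $P$ an adelic divisor $\Db_P$ on $S$, of self-intersection zero. Its height function is $t\mapsto \hat h_{E_t}(P_t)$. Our argument has three steps.

First, the points of bad reduction have height zero for \emph{every} $\Db_P$. This follows easily from local expansions of the kind used in \cite{silvar}; compare \cite{DWY} for the Legendre family. Second, we thicken these points into an adelic divisor of degree one which is close to all the normalized $\Db_P$ at once. By the Hodge index theorem, the archimedean curvature measures of the normalized $\Db_P$ are then close to each other. Third, we show that a space of sections of large dimension cannot have this property, because some real combination of sections must concentrate part of its mass on a small piece of $S(\C)$.

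The second step is a form of quantitative equidistribution of small points, in the line of Szpiro, Ullmo and Zhang \cite{SUZ}, Favre and Rivera-Letelier \cite{FRL} and Fili \cite{fili}. Green functions supported on discs are used as in the work of Bost and Charles \cite{BC}. To handle covers at wild primes we use a variant of a theorem of Dwork and Robba \cite{DR}, and the variation of the different along a radius, which was studied by L\"utkebohmert \cite{lut} and by Cohen, Temkin and Trushin \cite{CTT}. As far as we know, these tools have not been applied to rank bounds before.


\section{Proofs}

Until \S\ref{sub:covers}, $E$ is any elliptic curve over $k(S)$ whose set $\Sigma\subset S(\kbar)$ of points of bad reduction is non-empty, and $j$ is its $j$-invariant. Implied constants are absolute unless otherwise stated.

We write $K$ for a sufficiently large finite extension of $k$. For a place $v$ of $K$, the absolute value $|\cdot|=|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. We put $\eps_v=1$ if $v$ is archimedean and $\eps_v=0$ otherwise. We let $S_v$ be the analytification of $S$ over $\C_v$, in the sense of Berkovich if $v$ is finite. The operator $dd^c$ is normalized by $dd^c\log|f|=\delta_{\operatorname{div}f}$.


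\subsection{The adelic divisor of a section}

We use the conventions of \cite[\S2]{DM23}. An integrable adelic $\R$-divisor $\Db=(D,(g_v))$ has curvature measures $c_1(\Db)_v=dd^cg_v+\delta_D$ and a height function $h_{\Db}$. The intersection pairing is
\begin{equation}
\label{eq:pairing}
\Db\cdot\Db'=h_{\Db}(D')+\sum_v n_v\int_{S_v}g'_v\,c_1(\Db)_v.
\end{equation}
It does not change when $K$ is enlarged. The arithmetic Hodge index theorem \cite[Corollary~7.1.2]{moriwaki} states that $\Db^2\leq 0$ when $\deg D=0$. Thus $\|\Db\|:=(-\Db^2)^{1/2}$ is a Euclidean seminorm on divisors of degree zero.

Let $P\in E(k(S))$ be of infinite order, and let $\lambda$ denote the N\'eron local heights, normalized as in \cite[Chap.~VI]{silII}. Put
$$
D_P=\sum_{c\in S(\kbar)}\lambda_{\ord_c}(P)\cdot c,\qquad g_{P,v}(t)=\lambda_v(P_t).
$$
By \cite[Theorem~1.1]{DM20}, $\Db_P=(D_P,(g_{P,v}))$ is a continuous semipositive adelic $\Q$-divisor defined over $k$. It satisfies
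\begin{equation}
\label{eq:DM}
\deg D_P=\hat h_E(P),\qquad \Db_P^{\,2}=0,\qquad h_{\Db_P}(t)=\hat h_{E_t}(P_t)\quad (t\notin\Sigma).
\end{equation}
Its formation commutes with finite base change of $S$. By the quasi-parallelogram law for $\lambda$, the map $P\mapsto\Db_P$ is quadratic modulo principal divisors (see \cite[\S3]{DM23}), so it extends to $E(k(S))\otimes\R$. The first two identities of \eqref{eq:DM} persist, being polynomial in $P$.

We write $|P|^2=\hat h_E(P)$, which is a Euclidean structure on $E(k(S))\otimes\R$. Traces of quadratic forms are taken with respect to it. We also write $\mu_{P,v}=c_1(\Db_P)_v$. This is a positive measure of mass $|P|^2$ which depends quadratically on $P$. It has continuous potentials, so it gives no mass to classical points.

Suppose that, over some open subset of $S_v$, the curve $E$ is the Tate curve $\mathbb{G}_m/q^{\Z}$ and $P$ is represented by an invertible analytic function $u$. Put $Y=-\log|q|$ and $a=-\log|u|$. According to \cite[Chap.~VI, Theorems~3.4 and 4.2]{silII},
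\begin{equation}
\label{eq:tate}
\lambda_v(P)=\frac{a^2}{2Y}-\frac1{12}\log|\Theta|,\qquad
\Theta=q\,u^{-6}\Bigl((1-u)\prod_{n\geq1}(1-q^nu)(1-q^nu^{-1})\Bigr)^{12}.
\end{equation}
Therefore, away from $\Sigma$,
\begin{equation}
\label{eq:mu}
\mu_{P,v}=dd^c\Bigl(\frac{a^2}{2Y}\Bigr).
\end{equation}
The right-hand side is unchanged if a real multiple of $Y$ is added to $a$, since $a$ and $Y$ are harmonic. Formula \eqref{eq:mu} holds for real $P$ too, if $a$ is chosen linearly in $P$.

\begin{lem}
\label{lem:zero}
We have $h_{\Db_P}(c)=0$ for all $c\in\Sigma$ and all $P\in E(k(S))\otimes\R$.
\end{lem}

\begin{proof}
We may assume that $P$ is a section of infinite order. We may also replace $P$ by a multiple and make a finite base change.

Suppose that $c$ is not a pole of $j$. After a base change, $E$ has good reduction at a point above $c$. The inertia group acts on the fibre through a non-trivial group of automorphisms, and it fixes the specialization of $P$. This specialization is thus killed by $6$, and we conclude by \eqref{eq:DM}.

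Suppose that $c$ is a pole of $j$. We may assume that $c\in S(K)$, that the reduction at $c$ is split multiplicative, and that $P$ meets the identity component. Let $s\in K(S)$ be a uniformizer at $c$. The Tate parameters of $E$ and $P$ are power series $q\in sK[[s]]$ and $u\in K[[s]]^\times$. By the implicit function theorem they converge near $s=0$ at every place. Write $\Theta=\theta s^m+\cdots$ with $\theta\in K^\times$. Formula \eqref{eq:tate} for the valuation $\ord_c$ shows that $D_P$ has multiplicity $m/12$ at $c$. At a place $v$ of $K$, the function $a$ stays bounded and $Y\to\infty$ as $s\to0$. Hence
$$
h_{\Db_P}(c)=\sum_v n_v\lim_{s\to0}\Bigl(g_{P,v}+\frac m{12}\log|s|_v\Bigr)=-\frac1{12}\sum_v n_v\log|\theta|_v=0. \qedhere
$$
\end{proof}


\subsection{A criterion for small rank}

Choose a finite set $\Sigma^+\supset\Sigma$ such that $M:=2g-2+\#\Sigma^+$ is positive. Fix an embedding $\kbar\subset\C$, and write $\mu_P$ for the corresponding measure on $S(\C)$. For a real function $f$ on $S(\C)$, let $\Dir(f)=\frac{1}{2\pi}\int|\nabla f|^2$ be its Dirichlet energy. If $f$ is smooth, then $\Dir(f)=-\int f\,dd^cf$.

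\begin{prop}
\label{prop:analytic}
Let $W\subset E(k(S))\otimes\R$ be a subspace, and let $\eta\geq0$. Assume that
\begin{equation}
\label{eq:close}
\Bigl|\int f\,\mu_P-\int f\,\mu_Q\Bigr|\leq\eta\,\Dir(f)^{1/2}
\end{equation}
for all smooth $f$ and all unit vectors $P,Q\in W$. Then $\dim W\ll 1+M\eta$.
\end{prop}

\begin{proof}
By approximation, \eqref{eq:close} holds for Lipschitz functions. We give $U=S(\C)\setminus\Sigma^+$ its complete hyperbolic metric, of area $2\pi M$.

Locally on $U$, we have $E=\C/(\Z+\Z\tau)$, and $P$ is given by a holomorphic function $z=\beta_1+\beta_2\tau$. The real functions $\beta=(\beta_1,\beta_2)$ are the Betti coordinates of $P$; we choose them linearly in $P$. Here $a^2/2Y=\pi(\im z)^2/\im\tau$, and \eqref{eq:mu} becomes the well-known formula (see \cite{CDMZ})
\begin{equation}
\label{eq:betti}
\mu_P=d\beta_1\wedge d\beta_2=|d\beta|^2\cdot(\text{area form}).
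\end{equation}
In this formula $\R^2$ carries the Hodge norm $|\beta|^2=|\beta_1+\beta_2\tau|^2/\im\tau$, and $|d\beta|$ is the norm of the derivative of $\beta$ along a unit tangent vector. The direction does not matter, since $d\beta_1+\tau\, d\beta_2=dz-\beta_2\,d\tau$ has type $(1,0)$. All of this is invariant under a change of basis in $\SL_2(\R)$. By the Schwarz-Pick lemma, $\tau$ does not increase distances. Consequently
\begin{equation}
\label{eq:pick}
\bigl|\nabla\log|\xi|\,\bigr|\leq\tfrac12\qquad\text{for every constant vector $\xi\neq0$.}
\end{equation}

\smallskip
\emph{Step 1: cutting $U$ into pieces.} We use the thick-thin decomposition \cite[Chap.~4]{buser}. Fix a small absolute constant $\delta>0$. The locus where the injectivity radius is less than $10\delta$ has $O(M)$ components. Each is an annulus or a punctured disc, bounded by at most two circles of length $O(1)$. Choose a maximal $\delta$-separated subset of the complementary locus. The discs $D$ of radius $\delta$ around its points cover that locus, and there are $O(M)$ of them.

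We call these discs and the thin components the \emph{pieces}. For a disc $D$, let $D^+$ be the concentric disc of radius $2\delta$. For a thin component $A$, let $A^+$ be the union of the $O(1)$ discs $D^+$ such that $D$ meets $\partial A$. For any piece $B$, put $f_B=\max(0,1-\operatorname{dist}(\cdot,B)/\delta)$, which extends to a Lipschitz function on $S(\C)$. Then
\begin{equation}
\label{eq:overlap}
\Dir(f_B)\ll1,\qquad \sum_B f_B\ll1,\qquad \sum_B 1_{B^+}\ll1.
\end{equation}
We claim that, for every $\theta>0$ and every piece $B$, there is a subspace of $W$, whose codimension is at most a constant $C(\theta)$, on which
\begin{equation}
\label{eq:compact}
\mu_P(B)\leq\theta\,\mu_P(B^+).
\end{equation}

\smallskip
\emph{Step 2: the claim for discs.} Identify $D^+$ with the unit disc, preserving the centre. Then $D$ lies in the disc of radius $2/3$. After a change of basis in $\SL_2(\R)$ we have $\tau(0)=i$, so that $\tau$ stays near $i$ and has bounded derivative on $D^+$. Subtract from $\beta$ its mean on $D^+$. This does not change $d\beta$, and $z$ remains holomorphic and linear in $P$. By \eqref{eq:betti} and the Poincar\'e inequality, $\|z\|_{L^2(D^+)}\ll\mu_P(D^+)^{1/2}$.

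Now require $z$ to vanish to order $m$ at $0$. These are $2m$ real linear conditions on $P$. They imply that $|z|+|z'|\ll(3/4)^m\|z\|_{L^2(D^+)}$ on $D$. Since $\beta_2=\im z/\im\tau$, we obtain
\begin{equation}
\label{eq:supdisc}
\sup_D|d\beta|\ll(3/4)^m\,\mu_P(D^+)^{1/2}.
\end{equation}
For $m$ large this gives \eqref{eq:compact}.

\smallskip
\emph{Step 3: the claim for thin components.} A generator of $\pi_1(A)$ acts on $\beta$ by an affine map whose translation part is linear in $P$. We impose the two conditions that this translation vanish. Then $\beta$ is a single-valued section of a flat $\SL_2(\R)$-bundle on $\overline A$, and $\mu_P=d\alpha$ for the single-valued form $\alpha=\frac12(\beta_1d\beta_2-\beta_2d\beta_1)$. We have $|\alpha|\leq|\beta|\,|d\beta|$.

We further require that $\beta$ vanish at one point of each boundary circle, and we impose the conditions of Step 2 for each disc which meets $\partial A$. Altogether we have imposed $O(m)$ conditions. By \eqref{eq:pick} and \eqref{eq:supdisc}, both $|\beta|$ and $|d\beta|$ are $\ll(3/4)^m\mu_P(A^+)^{1/2}$ on $\partial A$. If $A$ is an annulus, Stokes' formula now gives \eqref{eq:compact} for $m$ large.

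If $A$ is a punctured disc, we must also check that the puncture does not contribute. Use coordinates $x\in\R/\Z$ and $y>y_0$ in which the metric is $(dx^2+dy^2)/y^2$. Let $b(y)$ and $e(y)$ be the $L^2(dx)$-norms of $\beta$ and of $\partial_x\beta$ at height $y$. Then $\int e^2\,dy=\mu_P(A)$ is finite, and \eqref{eq:pick} gives $b'\leq e+b/2y$. Thus $(b/\sqrt y)'\leq e/\sqrt y$, and the Cauchy-Schwarz inequality gives $b^2=O_P(y\log y)$. As $\int dy/(y\log y)$ diverges, we must have $\liminf_{y\to\infty}b(y)e(y)=0$. So the integral of $\alpha$ tends to $0$ along a sequence of circles shrinking to the puncture. The claim is proved.

\smallskip
\emph{Step 4: conclusion.} Let $r=\dim W$. For a function $f$, let $T(f)$ be the quadratic form $P\mapsto\int f\mu_P$ on $W$. Then $\tr T(1)=r$. By \eqref{eq:close} and \eqref{eq:overlap}, the eigenvalues of $T(f_B)$ differ from each other by $O(\eta)$. Since $1_B\leq f_B$, every unit vector $P\in W$ satisfies
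$$
\mu_P(B)\leq\frac1r\tr T(f_B)+O(\eta).
$$
We compute $\tr T(1_B)$ in an orthonormal basis adapted to the subspace in \eqref{eq:compact}, and find
$$
\tr T(1_B)\leq\theta\tr T(1_{B^+})+C(\theta)\Bigl(\frac1r\tr T(f_B)+O(\eta)\Bigr).
$$
The pieces cover $U$. Summing over them and using \eqref{eq:overlap}, we get $r\ll\theta r+C(\theta)(1+M\eta)$. It remains to take $\theta$ small.
\end{proof}

\begin{prop}
\label{prop:criterion}
Let $W\subset E(k(S))\otimes\R$ be a subspace. Let $\Cb$ be an integrable adelic $\R$-divisor of degree one on $S_K$, and let $\delta\geq0$ be such that
$$
2\,\Db_P\cdot\Cb-\Cb^2\leq\delta\qquad\text{for all unit vectors $P\in W$.}
$$
Then $\dim W\ll 1+M\,([k:\Q]\,\delta)^{1/2}$.
\end{prop}

\begin{proof}
Let $P,Q\in W$ be unit vectors. Since $\Db_P^{\,2}=0$, the hypothesis says that $\|\Db_P-\Cb\|^2\leq\delta$. Hence $\|\Db_P-\Db_Q\|\leq2\sqrt\delta$. Although $\Cb$ is only defined over $K$, this last divisor is defined over $k$.

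Let $v$ be the complex place of $k(i)$ given by our embedding; its weight is $n_v\geq1/[k:\Q]$. For a smooth function $f$, let $\overline f$ be the zero divisor with Green function $f$ at $v$ and $0$ at the other places of $k(i)$. By \eqref{eq:pairing},
$$
\|\overline f\|^2=n_v\Dir(f),\qquad(\Db_P-\Db_Q)\cdot\overline f=n_v\int f\,(\mu_P-\mu_Q).
$$
The Cauchy-Schwarz inequality gives \eqref{eq:close} with $\eta=2([k:\Q]\delta)^{1/2}$.
\end{proof}


\subsection{Discs around the points of bad reduction}

We now construct divisors $\Cb$ for Proposition~\ref{prop:criterion}. We begin with a variant of a theorem of Dwork and Robba \cite{DR}, which we prove in the form that we need.

\begin{lem}
\label{lem:split}
Let $v$ be a finite place above $p$, and let $X$ be a smooth finite cover of the disc $\{|s|<R\}$ over $\C_v$. Assume that the orbits of the $p$-subgroups of its monodromy group have length at most $p^a$.
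\begin{enumerate}
\item[1)] Let $\rho<R$ belong to $|\C_v^\times|$, and let $x\in X$ lie above the Gauss point of radius $\rho$. For every function $\varphi$ meromorphic near $x$ and every $n\geq0$,
$$
\Bigl|\frac1{n!}\frac{d^n\varphi}{ds^n}(x)\Bigr|\leq|\varphi(x)|\,\bigl(|p|^{2a}\rho\bigr)^{-n}.
$$
\item[2)] If the cover is \'etale, then it is split over $\{|s|<|p|^{2a}R\}$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Let $F$ be the completed residue field at the Gauss point. The Taylor expansion $\mathcal T(\varphi)=\sum\varphi^{(n)}z^n/n!$ is a ring homomorphism $F\to F[[z]]$, and it extends uniquely to each finite extension $L$ of $F$. Say that $L$ \emph{has radius $\varrho$} if $\mathcal T(\varphi)$ converges for $|z|<\varrho$ for all $\varphi\in L$. In that case $|\varphi^{(n)}/n!|\leq|\varphi|\varrho^{-n}$, because $\mathcal T(\varphi)$ is invertible on this disc when $\varphi\neq0$. The field $F$ has radius $\rho$.

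Suppose that $L$ has radius $\varrho$. By Hensel's lemma, applied on each closed disc $|z|\leq\varrho'<\varrho$, every unramified extension of $L$ has radius $\varrho$. By the binomial series, every extension $L(\varphi^{1/p})$ has radius $|p|^{p/(p-1)}\varrho\geq|p|^2\varrho$.

The value group of $F$ is divisible, so inertia groups over $F$ are $p$-groups. After an unramified extension, the completed residue field at $x$ therefore has degree at most $p^a$, and it is obtained by successive cyclic extensions of degree $p$. So it has radius $|p|^{2a}\rho$.

2) Let $X_\rho$ be the preimage of the closed disc of radius $\rho$. The derivation $d/ds$ preserves $\mathcal O(X_\rho)$. By 1) and the maximum principle, the Taylor series of any $\varphi\in\mathcal O(X_\rho)$ at a point above $s=0$ converges for $|s|<|p|^{2a}\rho$, and is bounded there by $\sup|\varphi|$. This defines a section through that point. Now let $\rho\to R$.
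\end{proof}

Let $c\in\Sigma$ be rational over $K$, and let $s\in K(S)$ be a uniformizer at $c$. A \emph{disc of radius $R$} at $c$ is an open neighbourhood $\Delta\subset S_v$ of $c$ which $s$ maps isomorphically onto $\{|s|<R\}$. Radii are taken in $|\C_v^\times|$. We let $\Delta(\rho)$ be the subdisc of radius $\rho$. We let $g_\rho$ be the function equal to $\log^+(\rho/|s|)$ on $\Delta$ and to $0$ elsewhere.

If $c$ is a pole of $j$, write $j=\gamma s^{-b}+\cdots$ with $\gamma\neq0$, and put $L_v(\rho)=\log|\gamma|_v-b\log\rho$. We say that $\Delta$ is \emph{good} if $R\leq1$, if $\Delta\cap\Sigma=\{c\}$, and if the relevant condition below holds.
\begin{enumerate}
\item[(a)] If $c$ is a pole of $j$, then $\bigl|\log|j|-L_v(|s|)\bigr|\leq\eps_v$ on $\Delta\setminus\{c\}$, and $L_v(R)\geq20\eps_v$.
\item[(b)] If $c$ is not a pole of $j$ and $v$ is finite, then $\max(1,|j|)$ is constant on $\Delta$.
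\end{enumerate}
Subdiscs of good discs are good. To a good disc we attach two radii $\rho'\leq\rho$:
\begin{equation}
\label{eq:radii}
\rho=\begin{cases}2^{-12}R&\text{if $v$ is archimedean,}\\ |96|_v^{24}R&\text{if $v$ is finite,}\end{cases}
\qquad
\log\frac{\rho}{\rho'}=\begin{cases}(L_v(\rho)+6\eps_v)/b&\text{if $c$ is a pole of $j$,}\\ 24\,\eps_v\log2&\text{otherwise.}\end{cases}
\end{equation}
What matters in the next lemma is that these radii do not depend on $P$.

\begin{lem}
\label{lem:half}
For every good disc and every $P\in E(k(S))\otimes\R$,
$$
\int g_{\rho'}\,\mu_{P,v}\leq\frac12\int g_\rho\,\mu_{P,v}.
$$
\end{lem}

\begin{proof}
By homogeneity and continuity, we may assume that $P$ is a section and replace it by a multiple. Put $J(\varrho)=\int g_\varrho\,\mu_{P,v}$. We shall use Jensen's formula in the following form. Suppose that, on a cover $s=\sigma^e$ of the disc, the pullback of $\mu_{P,v}$ has a continuous potential $V$ with $V(0)=0$. Then $J(\varrho)$ is the mean of $V$ over $|s|=\varrho$. At a finite place, the mean is the value at the Gauss point.

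\smallskip
\emph{Case 1: $c$ is a pole of $j$.} By (a), the Tate parameter $q$ is an analytic function on $\Delta$, and $|Y-L_v(|s|)|\leq2\eps_v$. The curve $E$ is the quadratic twist of the Tate curve by a function of even order away from $c$. Up to a square, this function is a power of $s$ times a unit. A unit on $\Delta$ is a square on $\Delta$ if $v$ is archimedean, and on $\Delta(|4|_vR)$ if $v$ is finite. So $E$ becomes the Tate curve over the cover $s=\sigma^2$ of $\Delta(\rho)$. If the reduction at $c$ is multiplicative, the double cover is not needed.

On the punctured $\sigma$-disc, $P$ is represented by an invertible function $u$. For finite $v$, this is because the punctured disc is simply connected. For archimedean $v$, we take $P$ in the identity component at $c$; it is then represented near $0$ by a holomorphic unit, which continues to the whole disc. After subtracting a multiple of $Y$ from $a$, we may thus assume that $a$ is harmonic on the whole disc. If $v$ is finite, this means that $a$ is constant. We apply Jensen's formula to $V=a^2/2Y$.

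The mean of $a^2$ over $|s|=\varrho$ is a non-decreasing function of $\varrho$. Moreover $L_v(\rho')=2L_v(\rho)+6\eps_v$, so the minimum of $Y$ on $|s|=\rho'$ is at least twice its maximum on $|s|=\rho$. Hence $J(\rho')\leq J(\rho)/2$. (If $\rho=R$, we compute $J(\rho)$ as a limit. If in addition $L_v(\rho)=0$, the finiteness of $J(\rho)$ forces $a=0$, and both sides vanish.)

\smallskip
In the remaining cases $c$ is not a pole of $j$. Then $E$ has good reduction on the cover $s=R_0\sigma^{12}$, where $|R_0|=R$ and $|\sigma|<1$. As in Lemma~\ref{lem:zero}, we may assume that $P$ passes through the origin of the fibre at $\sigma=0$.

\smallskip
\emph{Case 2: $v$ is archimedean.} Take $V=\pi(\im z)^2/\im\tau$ with $z(0)=0$. The radii $\rho$ and $\rho'$ correspond to $|\sigma|=1/2$ and $|\sigma|=1/8$. The mean of $(\im z)^2$ on the second circle is at most $1/16$ of its mean on the first. By Harnack's inequality, $\im\tau/\im\tau(0)$ is at most $3$ on the first circle and at least $7/9$ on the second. Hence $J(\rho')\leq\frac{27}{112}J(\rho)$.

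\smallskip
\emph{Case 3: $v$ is finite.} We show that $\mu_{P,v}$ vanishes on $\Delta(\rho)$. If $|j|>1$ on $\Delta$, then as in Case~1 the curve $E$ is a Tate curve on the $\sigma$-disc above $\Delta(\rho)$. Now $q$ and $u$ are units on a disc, so $a^2/2Y$ is constant.

Suppose that $|j|\leq1$ on $\Delta$. Choose $n\in\{3,4\}$ prime to $v$. The order of $\GL_2(\Z/n\Z)$ divides $96$, so Lemma~\ref{lem:split} shows that $E[n]$ is split over the disc $|\sigma|<|96|^2$, which lies above $\Delta(\rho)$. The modular curve $Y(n)$ is a fine moduli space, finite over $\Z[1/n][j]$ (see \cite{KM}). Therefore $E$ extends to an elliptic curve over the local ring of analytic functions bounded by $1$ on this open disc. We fix a Weierstrass equation with unit discriminant over that ring.

This equation has the same reduction $\widetilde E$ at all points of the disc. Reducing $P$ gives a map from the Berkovich disc to $\widetilde E$. No point maps to the generic point, by L\"uroth's theorem, because the residue curves of the disc are rational. The preimage of each closed point is open, so the map is constant, equal to the origin. Thus $\lambda_v(P)=\frac12\log|x(P)|$ throughout the disc, and the curvature vanishes there.
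\end{proof}

An \emph{adelic good disc} at $c$ is a family of good discs $\Delta_v$, one for each place $v$, such that for almost all $v$ the radius is $1$ and $\Delta_v$ is the residue disc of $c$ in a fixed model of $S$. Such families exist: at each place small discs are good, and at almost all places the residue disc is good. Note that $\rho_v=\rho'_v=1$ for almost all $v$.

The pair $(c,(g_{\rho_v}))$ is then a semipositive adelic divisor. Its curvature at $v$ is a probability measure on the boundary of $\Delta_v(\rho_v)$, and by \eqref{eq:pairing} its self-intersection is $\sum_vn_v\log\rho_v$. The same holds with $\rho'_v$ in place of $\rho_v$.

\begin{prop}
\label{prop:discs}
Let $c_1,\dots,c_m$ be distinct points of $\Sigma$, with adelic good discs $(\Delta_{i,v})$. Assume that, for each $v$, the discs $\Delta_{i,v}(\rho_{i,v})$ are pairwise disjoint. Then
$$
\rk E(k(S))\ll 1+\frac Mm\Bigl([k:\Q]\sum_{i=1}^m\sum_vn_v\log\frac1{\rho'_{i,v}}\Bigr)^{1/2}.
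$$
\end{prop}

\begin{proof}
Let $\overline c_i$ be the divisor $c_i$ with Green functions $2g_{\rho'_{i,v}}-g_{\rho_{i,v}}$. By \eqref{eq:pairing} and Lemmas~\ref{lem:zero} and~\ref{lem:half}, we have $\Db_P\cdot\overline c_i\leq0$ for all $P$. By disjointness, $\overline c_i\cdot\overline c_{i'}=0$ for $i\neq i'$. Finally, \eqref{eq:pairing} gives
$$
\overline c_i^{\,2}=\sum_vn_v\Bigl(2\log\rho'_{i,v}-\log\rho_{i,v}-2\log\frac{\rho_{i,v}}{\rho'_{i,v}}\Bigr)\geq4\sum_vn_v\log\rho'_{i,v}.
$$
We apply Proposition~\ref{prop:criterion} with $\Cb=\frac1m\sum_i\overline c_i$ and $\delta=-\Cb^2$.
\end{proof}


\subsection{Proof of Theorem~\ref{thm:covers}}
\label{sub:covers}

In this subsection and the next, implied constants may depend on $E$ and $T$. We apply the preceding results to $E$ over $k'(S')$, and we let $r$ be its rank. For $\Sigma^+$ we take the preimage of a fixed set which contains $\Sigma\cup T$ and has at least three points. Then $M\ll d$, and $r\ll d$ by \eqref{eq:geom}. We write $w=w(\pi)$.

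\begin{proof}[Proof of 2)]
Let $c\in\Sigma$ be a point above which $\pi$ is unramified. Independently of $\pi$, fix a uniformizer $s$ and an adelic good disc $(\Delta_v)$ at $c$, with radii $R_v$, containing no point of $T\setminus\{c\}$. The cover is split over $\Delta_v$ if $v$ is archimedean. By Lemma~\ref{lem:split}, it is split over $\Delta_v(|w|_v^2R_v)$ if $v$ is finite.

We thus obtain pairwise disjoint adelic good discs at the $d$ points above $c$, with uniformizer $s\circ\pi$. We have $\sum_{v\nmid\infty}n_v\log|w|_v^{-1}=\log w$. So \eqref{eq:radii} shows that $\sum_vn_v\log(1/\rho'_v)\ll\log2w$ at each of these points. Proposition~\ref{prop:discs}, with $m=d$, gives \eqref{eq:main2}.
\end{proof}

If $\pi$ is highly ramified above all of $\Sigma$, there are too few points of bad reduction on $S'$ for this argument. We shall instead pull back a divisor from $S$, and estimate its intersection with $\Db_P$ on average over $P$.

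Since $E$ is not isotrivial, $j$ has a pole $c$. We may assume that the reduction at $c$ is multiplicative. Indeed, we can replace $S$ by a fixed double cover ramified at $c$, and $S'$ by a geometric component of the fibre product. This enlarges $T$ in a fixed way, multiplies $[k':k]$ by a bounded factor, and increases neither $d$ nor $w$.

Independently of $\pi$, fix a uniformizer $s$ and an adelic good disc $(\Delta_v)$ at $c$ containing no point of $T\setminus\{c\}$. Let $\rho_v$ and $\rho'_v$ be as in \eqref{eq:radii}. We define positive semi-definite quadratic forms on $E(k'(S'))\otimes\R$ by
$$
I_v(P)=\int_{S'_v}(g_{\rho_v}\circ\pi)\,\mu_{P,v}.
$$

\begin{lem}
\label{lem:trace}
\begin{enumerate}
\item[1)] If $v$ is archimedean, then $\tr I_v\leq2r\log(\rho_v/\rho'_v)$.
\item[2)] If $v$ is finite, then $\tr I_v\leq d\,\bigl(12\log|w|_v^{-1}+L_v(\rho_v)/b\bigr)$.
\end{enumerate}
\end{lem}

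\begin{proof}
1) The preimage of $\Delta_v$ is a disjoint union of discs on which $s=\sigma^e$. Case~1 of the proof of Lemma~\ref{lem:half} applies on each of them, and gives $\int(g_{\rho'_v}\circ\pi)\mu_{P,v}\leq I_v(P)/2$. Since $g_{\rho_v}-g_{\rho'_v}\leq\log(\rho_v/\rho'_v)$, we get $I_v(P)\leq2\log(\rho_v/\rho'_v)|P|^2$.

\smallskip
2) We shall bound the trace by the topology of the cover above small discs, and this topology by the different. Put $y=-\log|s\circ\pi|$ and $t_0=-\log\rho_v$. For $t\geq t_0$, let $\Omega_t$ be the part of $\pi^{-1}(\Delta_v\setminus\{c\})$ where $y>t$. Then
\begin{equation}
\label{eq:layers}
I_v(P)=\int_{t_0}^\infty\mu_{P,v}(\Omega_t)\,dt.
\end{equation}
On $\Omega_{t_0}$ the curve $E$ is a Tate curve, with $Y=Y(y)=\log|\gamma|_v+by$.

Let $\omega=\pi^*(ds/s)$. Let $\Gamma\subset S'_v$ be a skeleton with an infinite leg towards each zero and pole of $s\circ\pi$ and of $\omega$. The complement of $\Gamma$ and of these points is a disjoint union of open discs, on each of which $y$ is constant. So $\Omega_t$ retracts onto $\Gamma_t=\Gamma\cap\Omega_t$. The function $y$ is harmonic on $\Gamma_t$: it is affine on edges, and its outgoing slopes at each vertex sum to zero. Its slope on the leg towards $c'\in\pi^{-1}(c)$ is the ramification index $e_{c'}$.

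We disregard the finitely many $t$ which are values of $y$ at vertices. A component $G$ of $\Gamma_t$ has two kinds of ends, namely legs and boundary ends (along which $y\to t$). It has at least one end of each kind, because the corresponding component of $\Omega_t$ maps onto the punctured disc. Let $b_1(G)$ be its first Betti number and $n(G)$ its number of ends. We call $G$ \emph{simple} if $b_1(G)=0$ and $n(G)=2$.

For a vertex $x$ of $\Gamma$, put $\kappa(x)=2g(x)-2+\operatorname{val}(x)$, where $g(x)$ is the genus of the residue curve and $\operatorname{val}(x)$ is the valence. Put $\chi(t)=\sum_{x\in\Gamma_t}\kappa(x)$. A component $G$ contributes at least $2b_1(G)-2+n(G)$ to $\chi(t)$. This number is non-negative, and it is positive unless $G$ is simple. Hence
\begin{equation}
\label{eq:nonsimple}
\sum_{G\text{ not simple}}\bigl(b_1(G)+n(G)\bigr)\leq3\chi(t).
\end{equation}

\smallskip
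\emph{Step 1: the topology.} We claim that
\begin{equation}
\label{eq:different}
\int_{t_0}^\infty\chi(t)\,dt\leq2d\log|w|_v^{-1}.
\end{equation}
Let $\Phi=-\log\|\omega\|$, for the usual norm on differentials (see \cite[\S2]{KRZB} or \cite{CTT}). At a point of type $2$, this norm is characterized by $\|d\varphi\|=1$ whenever $|\varphi|=1$ and the reduction of $\varphi$ is a separating element. The function $\Phi$ is continuous on $\Gamma$ and affine on edges. Its slope in a given direction at $x$ is one plus the order, in that direction, of the reduction of $\omega$. This order is zero in the directions which leave $\Gamma$. So the slopes of $\Phi$ along $\Gamma$ at $x$ sum to $\kappa(x)$. On the leg towards $c'$, the function $\Phi$ is constant, equal to $-\log|e_{c'}|_v\geq0$.

Let $t>t_0$ with $e^{-t}\in|\C_v^\times|$. Let $x$ be the limit point of a boundary end of $\Gamma_t$, and choose $\varphi$ as above at $x$. Lemma~\ref{lem:split} gives $|s\,d\varphi/ds|\leq|w|_v^{-2}$ at $x$, that is, $\Phi(x)\leq2\log|w|_v^{-1}$. Let $m_x>0$ be the slope of $y$ along this end. By harmonicity, $\sum m_x=\sum e_{c'}=d$. Green's formula for the functions $y-t$ and $\Phi$ on $\Gamma_t$ reads
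$$
\sum_{x\in\Gamma_t}\kappa(x)\,(y(x)-t)=\sum_{\text{boundary ends}}m_x\Phi(x)+\sum_{c'}e_{c'}\log|e_{c'}|_v\leq2d\log|w|_v^{-1}.
$$
The left-hand side is $\int_t^\infty\chi$. Letting $t\to t_0$ proves \eqref{eq:different}.

\smallskip
\emph{Step 2: the mass of a component.} Let $Q_G(P)$ be the $\mu_{P,v}$-mass of the component of $\Omega_t$ which retracts onto $G$. This quadratic form lies between $0$ and $|P|^2$, so its trace is at most its rank.

On the topological universal cover of the component, each section is represented by an invertible function $u$. The function $a=-\log|u|$ factors through the universal cover of $G$ and is harmonic there. Deck transformations change it by multiples of $Y$. We choose $a$ linearly in $P$. With $b_1(G)$ linear conditions on $P$ we can make $a$ single-valued. With $n(G)-1$ more, its slopes vanish at all ends, so that it is constant. One last condition makes it zero, and then $Q_G(P)=0$ by \eqref{eq:mu}. Thus
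$$
\tr Q_G\leq b_1(G)+n(G).
$$
By \eqref{eq:nonsimple}, the non-simple components contribute at most $3\int_{t_0}^\infty\chi$ to the trace of \eqref{eq:layers}.

\smallskip
\emph{Step 3: the simple components.} On a simple component, every harmonic function is an affine function of $y$, and is constant on the side branches. In particular, if the component $G(c',t)$ which contains the end of the leg towards $c'$ is simple, then it stays simple as $t$ increases. Let $t_{c'}\geq t_0$ be the infimum of the $t$ for which it is simple. Counting legs in \eqref{eq:nonsimple} gives
$$
\sum_{c'}(t_{c'}-t_0)\leq3\int_{t_0}^\infty\chi.
$$
For $t>t_{c'}$, the function $a$ is equal on $G(c',t)$, modulo multiples of $Y$, to a constant $\alpha(P)$ which is linear in $P$. By \eqref{eq:mu},
$$
Q_{G(c',t)}(P)=\frac{e_{c'}\,b\,\alpha(P)^2}{2\,Y(t)^2}.
$$
This form has rank at most one, hence trace at most one. Letting $t\to t_{c'}$, we see that the trace of $e_{c'}b\alpha^2/2$ is at most $Y(t_{c'})^2$. Therefore
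$$
\int_{t_{c'}}^\infty\tr Q_{G(c',t)}\,dt\leq\frac{Y(t_{c'})}b=(t_{c'}-t_0)+\frac{L_v(\rho_v)}b.
$$
There are at most $d$ points $c'$. Adding up all contributions, we obtain $\tr I_v\leq6\int_{t_0}^\infty\chi+dL_v(\rho_v)/b$. We conclude by \eqref{eq:different}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}, 1)]
Put $I=\sum_vn_vI_v$. The radii $\rho_v$ and $\rho'_v$ do not depend on $\pi$, and $L_v(\rho_v)=0$ for almost all $v$. So Lemma~\ref{lem:trace} gives $\tr I\ll d\log2w$. We may assume that $r\geq1$. At least half of the eigenvalues of $I$ are at most $2\tr I/r$. Hence there is a subspace $W$, of dimension at least $r/2$, on which
$$
I(P)\ll\frac{d\log2w}r\,|P|^2.
$$
Let $\Cb=\frac1d\pi^*(c,(g_{\rho_v}))$. It has degree one, and $-\Cb^2=\frac1d\sum_vn_v\log(1/\rho_v)\ll1/d$. It is supported on poles of $j$, so Lemma~\ref{lem:zero} and \eqref{eq:pairing} give $\Db_P\cdot\Cb=I(P)/d$. As $r\ll d$, Proposition~\ref{prop:criterion} applies to $W$ with $\delta\ll(\log2w)/r$. It yields
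$$
r\ll1+d\,\Bigl(\frac{[k':k]\log2w}{r}\Bigr)^{1/2},
$$
which implies \eqref{eq:main1}.
\end{proof}


\subsection{Proof of Corollary~\ref{cor:towers}}

We first observe that $w(\pi_1\circ\pi_2)\leq w(\pi_1)w(\pi_2)$. Indeed, let a $p$-subgroup of the monodromy group of $\pi_1\circ\pi_2$ act on a fibre. An orbit maps onto an orbit in the fibre of $\pi_1$, and the fibres of this map are orbits of $p$-subgroups of the monodromy group of $\pi_2$.

1) Let $\delta_1,\dots,\delta_n$ be the degrees of the first $n$ steps. Each of them is at most $d_n/2^{n-1}$. By Chebyshev's estimate $\log\operatorname{lcm}(1,\dots,\delta)\ll\delta$, we get
$$
\log2w(S_n\to S)\ll\delta_1+\dots+\delta_n\ll n2^{-n}d_n.
$$
We now apply \eqref{eq:main1}.

2) In the Galois case, $w=d$. In the solvable case, factor the cover over $\kbar$ into covers with primitive monodromy groups. These groups are solvable. By the theorem of P\'alfy and Wolf \cite{palfy,wolf}, a primitive solvable group of degree $\delta$ has order at most $\delta^4$. Hence $w\leq d^4$. In both cases $\log2w\ll\log d$, and Theorem~\ref{thm:covers} applies. \qed


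\subsection{Proof of Theorem~\ref{thm:line}}

Implied constants are again absolute. Put $D=4A^3+27B^2$, so that $j=6912A^3/D$. Let $n$ be the degree of the minimal discriminant divisor on $\mathbb P^1$. The polynomials $A^3$ and $D$ have degree at most $n$, and $n\leq6N$ by Szpiro's inequality \cite[Theorem~5.1]{HS}. We have $N\geq4$ by \eqref{eq:geom}.

Since the equation is minimal, the roots of $D$ are exactly the finite points of $\Sigma$. Their number $m$ satisfies $N/4\leq m\leq N$, and we may take $M\ll N$. We shall apply Proposition~\ref{prop:discs} to these points.

Let $H_v$ be the maximum of $1$ and of the $v$-adic absolute values of the coefficients of $A^3$ and $D$. Let $h(\cdot)$ denote the Weil height of an algebraic number. Standard inequalities for heights of polynomials give
\begin{equation}
\label{eq:heights}
\sum_vn_v\log H_v\ll h+\log n,\qquad\sum_{D(c)=0}h(c)\ll h+\log n.
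\end{equation}

Fix a root $c$ of $D$, and put $s=t-c$ and $H_v(c)=H_v\max(1,|c|_v)^n$. Let $F$ be a non-zero polynomial among $A^3$ and $D$. Write $F=\sum_{i\geq e}F_is^i$ with $F_e\neq0$. Then
\begin{equation}
\label{eq:taylor}
|F_i|_v\leq(n+1)^{(i+1)\eps_v}H_v(c).
\end{equation}
We set
$$
R_{F,v}=\frac{|F_e|_v}{\bigl(10(n+1)^{e+2}\bigr)^{\eps_v}H_v(c)}\leq1.
$$
For $|s|<R_{F,v}$, it follows from \eqref{eq:taylor} that $|F/(F_es^e)-1|$ is less than $1$ if $v$ is finite, and at most $1/9$ if $v$ is archimedean.

Let $\gamma$ be the leading Laurent coefficient of $j$ at $c$, with $\gamma=1$ if $j$ is identically zero. Put
$$
R_v=\exp(-20\eps_v)\cdot\min\bigl(|\gamma|_v,|\gamma|_v^{-1}\bigr)\cdot\min_FR_{F,v}.
$$
By the above, the discs $\{|s|<R_v\}$ contain no other root of $D$, and they satisfy (a) or (b). They form an adelic good disc at $c$. As $c$ varies, the subdiscs of radius $\rho_v$ are pairwise disjoint: at a finite place no disc contains the centre of another, and at an archimedean place we have in addition $\rho_v\leq R_v/2$.

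Put $e_c=\sum_F\ord_cF$ and
$$
\Lambda(c)=h+n\,h(c)+(e_c+1)\log n.
$$
By the product formula and \eqref{eq:heights}, we have $\sum_vn_v\log(1/R_{F,v})\ll\Lambda(c)$. By \eqref{eq:taylor}, we have $h(F_e)\ll\Lambda(c)$, and hence $h(\gamma)\ll\Lambda(c)$. Moreover, \eqref{eq:radii} gives
$$
\log(\rho_v/\rho'_v)\leq\log^+|\gamma|_v+\log(1/\rho_v)+24\eps_v.
$$
Therefore $\sum_vn_v\log(1/\rho'_v)\ll\Lambda(c)$.

Finally, $\sum_ce_c\leq2n$, so that $\sum_c\Lambda(c)\ll N(h+\log N)$ by \eqref{eq:heights}. Since $M\ll m$, Proposition~\ref{prop:discs} gives \eqref{eq:line}. \qed


\end{document}
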